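\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\zz}{{\boldsymbol\zeta}}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title[Beaded layers for the Keller-Segel system]{Beaded layers and the failure of mass quantization for the higher-dimensional Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

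\begin{document}
\subjclass[2020]{35J61 (primary), and 35B32, 35B44, 92C17 (secondary)}
\keywords{Keller-Segel system, mass quantization, boundary concentration, symmetry breaking, Lin-Ni conjecture}

\begin{abstract}
In a planar domain, the steady states of the Keller-Segel system with a given mass form a compact set unless the mass is a multiple of $4\pi$. We show that this picture breaks down in every dimension $N\ge3$. In a ball, and in any smooth bounded domain with the symmetry of a torus of revolution, \emph{every} sufficiently large mass is carried by an unbounded sequence of steady states. They concentrate along $(N-2)$-dimensional minimal submanifolds of the boundary, with limit densities that fill a half-line. For the logarithmic sensitivity, the same mechanism shows that the Lin-Ni uniqueness property fails in the ball for an interval of supercritical exponents when $N\ge4$.
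\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model of Keller and Segel \cite{KS} describes cells of density $u$ that climb the gradient of a chemical of concentration $v$, which they release themselves. In a smooth bounded domain $D\subset\R^N$ it reads
\begin{equation}\label{ks}
\left\{\begin{aligned}
&\pp_tu=\nabla\cdot\left(\nabla u-u\nabla\Phi(v)\right)&&\hbox{in } D,\\
&\pp_tv=\Delta v-\mu v+u&&\hbox{in } D,\\
&\pp_\nu u=\pp_\nu v=0&&\hbox{on }\pp D,
\end{aligned}\right.
\end{equation}
where $\mu>0$ is the degradation rate and $\Phi$ is the sensitivity function. The flow preserves the mass $M=\int_Du$, so the basic problem about equilibria is to describe those of a given mass.

At a steady state, $u$ is a multiple of $e^{\Phi(v)}$. We are mainly concerned with the linear sensitivity $\Phi(v)=v$. After a dilation we may take $\mu=1$. Then $u=\ep^2e^v$ for some $\ep>0$, and
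\begin{equation}\label{p}
-\Delta v+v=\ep^2e^v\ \hbox{ in } D,\qquad \pp_\nu v=0\ \hbox{ on }\pp D.
\end{equation}

In dimension two the theory of \eqref{p} rests on \emph{mass quantization}. Building on Brezis and Merle \cite{BM} and Li and Shafrir \cite{LS}, Senba and Suzuki \cite{SS} and Wang and Wei \cite{WW} showed that an unbounded sequence of steady states with bounded mass leaves a mass $8\pi$ at each interior blow-up point and $4\pi$ at each boundary one. Hence the steady states of a mass $M\notin4\pi\mathbb N$ form a compact set. This is the starting point of the existence theory by variational and topological methods, see for instance \cite{Ba}. Concentrating solutions were built by del Pino and Wei \cite{DW}, and solutions with unbounded mass by del Pino, Pistoia and Vaira \cite{DPV}.

In dimension $N\ge3$ the problem is supercritical and much less is known. Radial solutions are studied in \cite{Bi,PV,BCN,BCF}. In domains with rotational symmetry, Agudelo and Pistoia \cite{AP} constructed solutions that concentrate, as $\ep\to0$, along $(N-2)$-dimensional minimal submanifolds of $\pp D$. Their cross-sections are planar bubbles, and the limit mass per unit $(N-2)$-volume is again a multiple of $4\pi$. The planar bubble is also the cross-section of the blowing-up rings of Hou, Nguyen and Song \cite{HNS}. A blow-up analysis for $-\Delta U=e^U$ in higher dimensions has been developed by Da Lio and Hyder \cite{DH} and by Fu, Wang, Wang and Wu \cite{FWWW}. It assumes a bound on the Dirichlet energy, which concentrating layers do not satisfy.

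This leaves open whether the central fact of the planar theory extends.

\smallskip
\emph{Is the mass of concentrating steady states quantized when $N\ge3$? Are the steady states of a given mass bounded, at least for most values of the mass?}
\smallskip

We show that both answers are negative, already in a ball. Write
\[
x=(x',x'')\in\R^2\times\R^{N-2},\qquad x'=re^{i\omega}.
\]
Let $\Gamma=O(2)\times\Gamma''$, where $\Gamma''=O(N-2)$ if $N\ge4$ and $\Gamma''$ is trivial if $N=3$. Throughout the paper $D$ is a smooth bounded $\Gamma$-invariant domain. Examples are balls, annuli, all solids of revolution in $\R^3$, and the domains of \cite{AP} whose orbits have a circle factor.

An orbit $\Xi(\zeta)$ is labelled by $\zeta=(r,h)$, where $h=x''$ if $N=3$ and $h=|x''|$ if $N\ge4$. Let $a(\zeta)$ be its $(N-2)$-dimensional volume. The orbits in $\pp D$ with $a>0$ form a smooth curve $\gamma$ in the $(r,h)$-plane. Those corresponding to critical points of $a|_\gamma$ are minimal submanifolds of $\pp D$, see \cite{HL}.

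Our first result says that the masses at which compactness is lost contain a half-line.

\begin{theo}\label{theo1}
There is a universal constant $C_0$ with the following property. If $N\ge3$ and $M>C_0\max_\gamma a$, then \eqref{ks} with $\Phi(v)=v$ and $\mu=1$ has a sequence of positive steady states $(u_n,v_n)$ such that
\[
\int_Du_n=M\quad\hbox{for all } n,\qquad \max_{\overline D}u_n\to\infty.
\]
\end{theo}

To describe these solutions we need their building block. In Section \ref{sec:bubbles} we find a number $\theta_0\in(\frac72\pi,4\pi)$ and, for each $\theta\in(\theta_0,4\pi)$, a solution $U_\theta(Y,z)$ of
\begin{equation}\label{cell}
-\Delta U=e^U\ \hbox{ in }\R^2\times\R,\qquad \frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R^2}e^U\,dY\,dz=2\theta,
\end{equation}
which is radial in $Y$, and even, $2\pi$-periodic and non-constant in $z$. Its density looks like a string of beads, and we call it a \emph{beaded bubble}. The planar bubble corresponds to $\theta=4\pi$.

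We place the beaded bubbles on an arc satisfying the following condition.
\begin{itemize}
\item[(A)] $\II\subset\gamma$ is a compact arc, and $a_*:=\max_\II a$ is not attained at its endpoints.
\end{itemize}
No non-degeneracy is required, and every domain has such an arc. Near $\II$, we denote by $s$ the arclength along $\gamma$ of the projection of a point onto $\pp D$. We also recall the free energy
\[
\mathcal E(u,v)=\int_D\Big(u\log u-uv+\tfrac12|\nabla v|^2+\tfrac12v^2\Big).
\]

Our second result gives solutions with $k$ layers of any density $\theta\in(\theta_0,4\pi)$.

\begin{theo}\label{theo2}
Assume {\rm(A)}. Let $k\ge1$, $\theta\in(\theta_0,4\pi)$ and $M=k\theta a_*$. For every large integer $n$ there are $\ep_n>0$, a solution $v_n$ of \eqref{p} with $\ep=\ep_n$, and distinct points $\zeta_1^n,\dots,\zeta_k^n\in\II$, such that $u_n=\ep_n^2e^{v_n}$ has mass exactly $M$. As $n\to\infty$:
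\begin{itemize}
\item[(i)] $a(\zeta_i^n)\to a_*$ for every $i$, and
\[
u_n\,dx-\theta\sum_{i=1}^k\mathcal H^{N-2}|_{\Xi(\zeta_i^n)}\rightharpoonup0;
\]
\item[(ii)] if $r_i,s_i$ are the values of $r,s$ at $\zeta_i^n$, then at distance $O(1/n)$ from $\Xi(\zeta_i^n)$
\[
\log u_n=U_\theta\Big(\frac{n(s-s_i)}{r_i},\frac{n\dist(x,\pp D)}{r_i},n\omega\Big)+2\log\frac n{r_i}+o(1);
\]
\item[(iii)] $\ep_n=n^{1-\theta/2\pi+o(1)}$ and $\mathcal E(u_n,v_n)=\big(2-\frac\theta{2\pi}+o(1)\big)M\log n\to+\infty$.
\end{itemize}
\end{theo}

If $a|_\II$ has a single maximum point, all the layers collapse onto one minimal submanifold. The limit density is then $k\theta$, which can be any large real number.

Our third result prescribes $\ep$ instead of the mass. The number of solutions with bounded mass grows faster than $1/\ep$.

\begin{theo}\label{theo3}
Assume {\rm(A)}. Let $k\ge1$ and $\theta_0<\theta'<\theta''<4\pi$. For every small $\ep>0$ and every integer $n\ge2$ such that
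\[
\theta:=2\pi+2\pi\frac{|\log\ep|}{\log n}\in[\theta',\theta''],
\]
problem \eqref{p} has a solution of mass $k\theta a_*+o(1)$ satisfying {\rm(i)} and {\rm(ii)} above, uniformly as $\ep\to0$. Different values of $n$ give different solutions. In particular, \eqref{p} has at least $\frac12\ep^{-2\pi/(\theta'-2\pi)}$ solutions of mass less than $4\pi ka_*$.
\end{theo}

Our last result concerns the logarithmic sensitivity $\Phi(v)=p\log v$. Up to a constant factor, which can be used to adjust the mass, the steady states now solve
\begin{equation}\label{lnt}
-\Delta v+\mu v=v^p,\quad v>0\ \hbox{ in } D,\qquad\pp_\nu v=0\ \hbox{ on }\pp D.
\end{equation}
For subcritical $p$ and small $\mu$ the only solution is constant \cite{LNT}. Whether this persists for $p\ge\frac{N+2}{N-2}$ is the question raised by Lin and Ni \cite{LN}, who confirmed it for radial solutions when $p$ is supercritical. It fails at the critical exponent, see \cite{WWY1,WWY2} and the references there. The supercritical constructions that we know of fix $\mu$ and let $p$ tend to the critical exponent \cite{DMP}, or take $\mu$ large \cite{DMM}. Here $p$ is fixed and $\mu$ is arbitrary.

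\begin{theo}\label{theo4}
Let $N\ge4$. There is $p_N\in\big(\frac{N+2}{N-2},\frac{N+1}{N-3}\big)$ with the following property. Suppose that $D$ meets the plane $\{x''=0\}$, for instance that $D$ is a ball. Then for every $p\in\big(p_N,\frac{N+1}{N-3}\big)$ and every $\mu>0$, problem \eqref{lnt} has an unbounded sequence of solutions.
\end{theo}

We add three comments.

First, the Li-Shafrir theorem itself has no analogue for $N\ge3$. The functions $w_n=U_\theta(nx_1,nx_2,nx_3)+2\log n$ solve $-\Delta w=e^w$ in $\R^N$, and $e^{w_n}$ converges to the measure of density $2\theta\notin8\pi\mathbb N$ on $\{x_1=x_2=0\}$. A failure of quantization is also known for higher-dimensional Ginzburg-Landau vortices \cite{PS}, where it comes from clusters of vortices. Here it occurs on a single layer.

Second, the beaded bubbles come from the instability of a self-gravitating isothermal cylinder, which is classical in astrophysics \cite{Na}; periodic equilibria were computed numerically in \cite{Cu}. We obtain them by bifurcation from a lower-dimensional solution, in the spirit of Dancer \cite{Da}. Using the order of a cyclic symmetry as the large parameter is an idea from \cite{WWY1}. The reduction, and the maximization that produces clusters, follow \cite{DW,WYZ,AP}. Two facts make the construction work. A Pohozaev identity shows that the mass of a beaded bubble moves strictly below $8\pi$ along the branch. As a consequence, the beaded bubble loses the dilation kernel of the planar one, and its mass becomes a free parameter.

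Third, the symmetry of $D$ is used throughout. It was conjectured in \cite{AP} that concentration on minimal submanifolds does not need symmetry. We expect the same for Theorem \ref{theo1} in generic domains of $\R^3$, but we do not prove it. The constants $\theta_0$ and $p_N$ are not explicit.

The paper is organized as follows. Section \ref{sec:bubbles} constructs the beaded bubbles and proves that they are non-degenerate. Section \ref{sec:green} expands Green's operator near an orbit. The approximate solution is defined in Section \ref{sec:approx} and corrected in Section \ref{sec:reduction}. Section \ref{sec:energy} computes the reduced energy. Theorems \ref{theo1}--\ref{theo3} are proved in Section \ref{sec:proofs} and Theorem \ref{theo4} in Section \ref{sec:log}. The Appendix collects some potential estimates.

\section{The beaded bubbles}\label{sec:bubbles}

Let $\CC=\R^2\times(\R/2\pi\mathbb Z)$, with points $(Y,z)$ and measure $dY\,dz/2\pi$. Put
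\[
\jY=(1+|Y|^2)^{1/2},\qquad\|f\|_q=\sup\jY^q|f|,\qquad m(f)=\int_\CC f.
\]
Let $\NN f$ be the Newtonian potential of $f$ on $\CC$, and let $\NN^0f=\NN f+\frac{m(f)}{2\pi}\log\jY$. By Lemma \ref{lem:pot},
\begin{equation}\label{pot}
\|\NN^0f\|_{1/2}+\|\nabla\NN^0f\|_{3/2}+\|\pp_z\NN f\|_3\le C\|f\|_3 .
\end{equation}
We work in the following spaces of functions that are even in $z$:
\[
\YY=\{f:\|f\|_3<\infty\},\qquad\XX=\{\phi\in L^\infty(\CC):\Delta\phi\in\YY\}.
\]
By Lemma \ref{lem:pot}, every $\phi\in\XX$ satisfies $m(\Delta\phi)=0$ and $\phi=\phi(\infty)-\NN^0\Delta\phi$ for a constant $\phi(\infty)$. With \eqref{pot} this has three consequences.
\begin{itemize}
\item The embedding $\XX\subset L^\infty$ is compact.
\item $\int\phi\Delta\psi=\int\psi\Delta\phi$ for all $\phi,\psi\in\XX$.
\item $\Delta:\XX\to\YY$ is Fredholm of index zero, and hence so is $\Delta+q$ for $q\in\YY$.
\end{itemize}
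The same holds in the subspaces of functions that are radial in $Y$.

The planar bubbles are
\[
U^\delta(Y)=\log\frac{8\delta^2}{(\delta^2+|Y|^2)^2},\qquad\delta>0 .
\]
Stereographic projection turns the quadratic form of $-\Delta_Y-e^{U^\delta}$ into $\int_{S^2}(|\nabla\phi|^2-2\phi^2)$. So this operator has exactly one negative eigenvalue in $L^2(\R^2)$. It is simple, and by scaling it equals $-\delta_0^2/\delta^2$ for some $\delta_0>0$. Let $Z$ be the eigenfunction for $\delta=\delta_0$. It is positive, radial and exponentially decaying, and we normalize it by $\int_{\R^2}Z^2=1$.

The bounded solutions of $\Delta_Y\phi+e^{U^{\delta_0}}\phi=0$ are spanned by $\pp_{Y_1}U^{\delta_0}$, $\pp_{Y_2}U^{\delta_0}$ and $Z_0=\frac{\delta_0^2-|Y|^2}{\delta_0^2+|Y|^2}$, see \cite{BP}. The $j$-th Fourier coefficient in $z$ of an element of $\ker_\XX(\Delta+e^{U^{\delta_0}})$ is, for $j\ge1$, either zero or an $L^2$ eigenfunction with eigenvalue $-j^2$. Therefore
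\begin{equation}\label{ker0}
\ker_\XX(\Delta+e^{U^{\delta_0}})={\rm span}\{\pp_{Y_1}U^{\delta_0},\ \pp_{Y_2}U^{\delta_0},\ Z_0,\ Z\cos z\}.
\end{equation}

We fix a smooth radial function $\eta\ge0$ on $\R^2$, supported in the unit disc and not identically zero.

\begin{prop}\label{prop:bubble}
There are $\theta_0\in(\frac72\pi,4\pi)$ and a family of solutions $U_\theta$ of \eqref{cell}, $\theta\in(\theta_0,4\pi)$, radial in $Y$, even and $2\pi$-periodic in $z$, with the following properties.
\begin{itemize}
\item[(i)] $U_\theta=\NN e^{U_\theta}+c(\theta)$ and $|U_\theta+\frac\theta\pi\log\jY|\le C$. The constant $c(\theta)$ is continuous in $\theta$, and so is $U_\theta$, locally uniformly on $\CC$.
\item[(ii)] $\ker_\XX(\Delta+e^{U_\theta})={\rm span}\{\pp_{Y_1}U_\theta,\pp_{Y_2}U_\theta\}$.
\item[(iii)] $\int_\CC\eta Y_1\pp_{Y_1}U_\theta<0$ and $\int_0^{2\pi}U_\theta(0,z)\cos z\,dz>0$.
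\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: bifurcation.} Let $\XX_0$ consist of the functions $\phi\in\XX$ that are radial in $Y$ and satisfy $\int e^{U^{\delta_0}}Z_0\phi=0$. For $\delta>0$, $\phi\in\XX_0$ and $m\in(7\pi,9\pi)$, set
\[
F(\delta;\phi,m)=\Delta\phi+\exp\Big(\frac m{8\pi}U^\delta+\phi\Big)-\frac m{8\pi}e^{U^\delta}.
\]
Since $m/2\pi>7/2$, this is a smooth map into the radial functions of $\YY$. It vanishes at $(\delta;0,8\pi)$ for every $\delta$. At any zero of $F$, the function $U=\frac m{8\pi}U^\delta+\phi$ solves $-\Delta U=e^U$, and $\int e^U=m$ because $\int\Delta\phi=0$.

The derivative in $(\phi,m)$ at $(\delta;0,8\pi)$ is
\[
L_\delta(\psi,\dot m)=(\Delta+e^{U^\delta})\psi+\frac{\dot m}{8\pi}e^{U^\delta}(U^\delta-1),
\]
which is Fredholm of index zero on $\XX_0\times\R$. Take $\delta=\delta_0$. We have $\int e^{U^{\delta_0}}Z_0=0$, and both $Z_0$ and $U^{\delta_0}$ decrease in $|Y|$. Hence $\int e^{U^{\delta_0}}Z_0(U^{\delta_0}-1)>0$. Testing against $Z_0$ shows that $\dot m=0$ on the kernel of $L_{\delta_0}$. By \eqref{ker0}, the kernel is spanned by $(Z\cos z,0)$. The range is orthogonal to $Z\cos z$, so it is the whole orthogonal complement.

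Differentiating the eigenvalue $-\delta_0^2/\delta^2$ gives
\[
\int_{\R^2}\pp_\delta\big(e^{U^\delta}\big)\big|_{\delta=\delta_0}Z^2=-\frac2{\delta_0}\ne0 .
\]
Thus $\pp_\delta L_\delta(Z\cos z,0)$ at $\delta_0$ is not in the range. These are the hypotheses of the Crandall-Rabinowitz theorem \cite[Theorem 1.7]{CR}. It provides a smooth curve of zeros $(\delta_t;\phi_t,m_t)$, for $|t|$ small, which starts from $(\delta_0;0,8\pi)$ and satisfies $\phi_t=tZ\cos z+O(t^2)$ in $\XX$. Let $U=U^{(t)}$ be the corresponding solution.

\emph{Step 2: the mass decreases.} By \eqref{pot},
\[
\nabla_YU=-\frac{m_t}{2\pi}\frac Y{|Y|^2}+O(|Y|^{-3/2}),\qquad U_z=O(|Y|^{-3}).
\]
Multiply $-\Delta U=e^U$ by $Y\cdot\nabla_YU$, integrate over $\{|Y|<R\}$ and let $R\to\infty$. The terms $-\Delta_YU$, $-U_{zz}$ and $e^U$ contribute $-m_t^2/4\pi$, $-\int U_z^2$ and $-2m_t$, respectively. Hence
\begin{equation}\label{poho}
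\frac{m_t(8\pi-m_t)}{4\pi}=\int_\CC U_z^2=\frac{t^2}2+O(t^3).
\end{equation}
So $m_t=8\pi-t^2/4+O(t^3)$, and by smoothness $\dot m_t<0$ for small $t>0$. We can therefore use $\theta=m_t/2$ as a parameter. Property (i) follows, with $c(\theta)=\frac{m_t}{8\pi}\log(8\delta_t^2)+\phi_t(\infty)$. Property (iii) holds for small $t>0$, because $\int\eta Y_1\pp_{Y_1}U^{\delta_0}<0$ and $Z(0)>0$.

\emph{Step 3: non-degeneracy.} Let $t>0$ be small and let $\psi\in\XX$ solve $\Delta\psi+e^U\psi=0$. We claim that
\begin{equation}\label{twoid}
\psi(\infty)=0,\qquad\int_\CC\psi_zU_z=0 .
\end{equation}
The function $\pp_tU^{(t)}$ solves the same equation as $\psi$, and it differs from $\frac{\dot m_t}{8\pi}U^{\delta_t}$ by an element of $\XX$. Green's formula on $\{|Y|<R\}$ gives, in the limit, $\dot m_t\psi(\infty)=0$. This is the first identity.

For the second, let $U^\sharp=Y\cdot\nabla_YU+2$. It is bounded, and a direct computation gives
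\[
\Delta U^\sharp+e^UU^\sharp=-2U_{zz}.
\]
Since $U_{zz}=\pp_z\NN(e^UU_z)$ lies in $\YY$ by \eqref{pot}, we have $U^\sharp\in\XX$. Testing against $\psi$ gives $\int\psi U_{zz}=0$, and \eqref{twoid} is proved.

The functions $\pp_{Y_1}U$ and $\pp_{Y_2}U$ belong to the kernel. Suppose that the kernel has dimension at least three along a sequence $t_j\downarrow0$. Then it contains $\psi_j$ with $\|\psi_j\|_\infty=1$ and $\int e^{U^{\delta_0}}\psi_j\,\pp_{Y_i}U^{\delta_0}=0$ for $i=1,2$. The $\psi_j$ are bounded in $\XX$. By \eqref{ker0}, a subsequence converges uniformly to $\alpha Z_0+\beta Z\cos z\ne0$.

Since $Z_0(\infty)=-1$, the first identity in \eqref{twoid} gives $\alpha=0$. Moreover $\pp_z\psi_j$ is bounded in $L^2$, and $t_j^{-1}\pp_zU^{(t_j)}\to-Z\sin z$ in $L^2$. So the second identity gives $\beta=0$. This contradiction proves (ii).
\end{proof}

\section{Anisotropic Green's operator}\label{sec:green}

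We call a function on $D$ \emph{$n$-symmetric} if it is $\Gamma''$-invariant, and even and $\frac{2\pi}n$-periodic in $\omega$. For $f\in L^\infty(D)$, let $\GG f$ be the solution of $-\Delta v+v=f$ with $\pp_\nu v=0$. The operator $\GG$ preserves $n$-symmetry and is compact from $L^\infty(D)$ to $C(\overline D)$. We write $\langle\cdot,\cdot\rangle$ for the scalar product of $H^1(D)$.

Near $\II$ we use the coordinates
\[
y_1=\int\frac{ds}{r(s)},\qquad y_2=\frac{\dist(x,\pp D)}{r(s)},
\]
where $r(s)$ is the value of $r$ along $\gamma$. They range over a rectangle in $\{y_2\ge0\}$, and we call the corresponding part of $\overline D$ the chart. We identify the points of $\II$ with their coordinates. On $\gamma$ we have $dr^2+dh^2+r^2d\omega^2=r^2(dy^2+d\omega^2)$. Hence, for $\Gamma''$-invariant functions supported in the chart,
\begin{equation}\label{coord}
\int_Df\,dx=\int fB\,dy\frac{d\omega}{2\pi},\qquad\int_D\nabla f\cdot\nabla g\,dx=\int A\nabla f\cdot\nabla g\,dy\frac{d\omega}{2\pi}.
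\end{equation}
On the right the gradients are taken in $(y,\omega)$, the coefficients $A(y)$ and $B(y)>0$ are smooth, and
\[
A(\zeta)=a(\zeta)\,{\rm Id},\qquad B(\zeta)=a(\zeta)r(\zeta)^2\qquad\hbox{for }\zeta\in\II .
\]
Fix a smooth cut-off function $\chi(y)$, supported in the chart and equal to $1$ near $\II$.

Given $\zeta\in\II$, we put $Y=n(y-\zeta)$ and $z=n\omega$. Let $R_\zeta=|Y|$ in the chart and $R_\zeta=n$ elsewhere, and define the weight
\[
w_\zeta=n^2(1+R_\zeta)^{-3}.
\]
To an $n$-symmetric $f$ with $|f|\le w_\zeta$ we associate
\[
\tau(f)=\frac1{a(\zeta)}\int_Df,\qquad\hat f(Y,z)=\frac{B\chi f}{n^2a(\zeta)} .
\]
The function $\hat f$ is extended by zero outside the chart, and then evenly to $Y_2<0$. We have $\|\hat f\|_3\le C$ and $m(\hat f)=2\tau(f)+O(1/n)$.

\begin{lemma}\label{lem:green}
There is a continuous function $H$ on $\overline D\times\II$, which is $\Gamma$-invariant and uniformly $C^{1/2}$ in its first variable, such that
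\begin{equation}\label{green}
\GG f=\chi\Big[\NN\hat f(Y,z)+\frac{\tau(f)}\pi\log n\Big]+\tau(f)H(\cdot,\zeta)+o(1)\qquad\hbox{as } n\to\infty .
\end{equation}
The error is uniform on $\overline D$, in $\zeta\in\II$, and in the $n$-symmetric functions $f$ with $|f|\le w_\zeta$.
\end{lemma}

\begin{proof}
For a function $P(y,\omega)$ and a $\Gamma''$-invariant test function $\psi$, define
\[
T_\zeta[P](\psi)=\int\Big(\chi\big(a(\zeta){\rm Id}-A\big)\nabla P\cdot\nabla\psi+a(\zeta)\psi\nabla P\cdot\nabla\chi-PA\nabla\chi\cdot\nabla\psi-B\chi P\psi\Big)dy\frac{d\omega}{2\pi}.
\]
The coefficients of $\psi$ and $\nabla\psi$ are bounded by $C(|P|+|y-\zeta||\nabla P|)$. We use the $W^{1,2N}$ estimate for the Neumann problem and the embedding $W^{1,2N}(D)\subset C^{1/2}(\overline D)$. They show that the $\Gamma''$-invariant solution $Q$ of $\langle Q,\cdot\rangle=T_\zeta[P]$ satisfies
\begin{equation}\label{w1p}
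\|Q\|_{C^{1/2}(\overline D)}\le C\big\||P|+|y-\zeta||\nabla P|\big\|_{L^{2N}({\rm supp}\,\chi)}.
\end{equation}
Let $H(\cdot,\zeta)$ be this solution for $P_\zeta=-\frac1\pi\log|y-\zeta|$. The coefficients of $T_\zeta[P_\zeta]$ depend continuously on $\zeta$ in $L^{2N}$, so $H$ has the stated regularity.

Now take $P=\NN\hat f(Y,z)+\frac{m(\hat f)}{2\pi}\log n$. It satisfies $-a(\zeta)\Delta_{y,\omega}P=B\chi f$, and $\pp_{y_2}P=0$ on $\{y_2=0\}$. Testing this equation against $\chi\psi$ and using \eqref{coord}, we find
\[
\langle\GG f-\chi P,\psi\rangle=\int_D(1-\chi^2)f\psi+T_\zeta[P](\psi).
\]
Here $(1-\chi^2)f=O(1/n)$. The difference $\widetilde P=P-\frac12m(\hat f)P_\zeta$ equals $\NN\hat f+\frac{m(\hat f)}{2\pi}\log|Y|$. By \eqref{pot}, the quantity $|\widetilde P|+|y-\zeta||\nabla\widetilde P|$ is at most $C|Y|^{-1/2}$ for $|Y|\ge1$, and at most $C(1-\log|Y|)$ for $|Y|\le1$. Its $L^{2N}$ norm is therefore $O(n^{-1/N})$. By \eqref{w1p},
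\[
\GG f-\chi P=\tfrac12m(\hat f)H(\cdot,\zeta)+O(n^{-1/N}).
\]
Replacing $m(\hat f)/2$ by $\tau(f)$ costs $O(n^{-1}\log n)$.
\end{proof}

Set $G(\cdot,\zeta)=-\frac\chi\pi\log|y-\zeta|+H(\cdot,\zeta)$. From \eqref{green} and \eqref{pot} we obtain three forms of the expansion:
\begin{align}
\GG f&=\NN\hat f+\tau(f)\Big(\frac{\log n}\pi+H(\zeta,\zeta)\Big)+o(1)&&\hbox{if } R_\zeta\le\sqrt n,\label{Gin}\\
\GG f&=\tau(f)G(\cdot,\zeta)+o(1)&&\hbox{if } R_\zeta\ge\sqrt n,\label{Gout}\\
\GG f&=\frac{\tau(f)}\pi\log\frac n{1+R_\zeta}+O\big(|\tau(f)|+\|\NN^0\hat f\|_0\big)+o(1)&&\hbox{on }\overline D.\label{Gall}
\end{align}

\section{The approximation of the solution}\label{sec:approx}

Write $\Lambda=2\log\ep$, so that \eqref{p} reads $v=\GG e^{v+\Lambda}$. We fix $k\ge1$ and treat two problems at once.
\begin{itemize}
\item[(M)] The number $\theta\in(\theta_0,4\pi)$ is given, $\Lambda$ is unknown, and we require $\int_De^{v+\Lambda}=M:=k\theta a_*$.
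\item[(E)] The number $\Lambda$ is given, and $\theta:=2\pi-\pi\Lambda/\log n$ belongs to $[\theta',\theta'']$.
\end{itemize}
We replace $\II$ by a connected component of $\II\cap\{a\ge(1-\sigma)a_*\}$ that contains a maximum point. For small $\sigma\in(0,\frac12)$ condition (A) is preserved. In case (M) we also require $\theta/(1-\sigma)<4\pi$.

The points $\zz=(\zeta_1,\dots,\zeta_k)$ vary in the compact set
\[
\OO_n=\big\{\zz\in\II^k:\ |\zeta_i-\zeta_j|\ge(\log n)^{-2k^2}\hbox{ for } i\ne j\big\}.
\]
All estimates below hold for large $n$, uniformly in $\zz\in\OO_n$ and, in case (E), in $\Lambda$. We write $a_i,r_i,R_i,w_i$ for the objects attached to $\zeta_i$. We also put $S=\sum_ia_i$ and $L_{ij}=-\log|\zeta_i-\zeta_j|$.

Let $\bar\theta=M/S$ in case (M) and $\bar\theta=\theta$ in case (E). In both cases $\bar\theta$ stays in a compact subset of $(\theta_0,4\pi)$. Define
\begin{equation}\label{bi}
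b_i=\bar\theta H(\zeta_i,\zeta_i)+\bar\theta\sum_{j\ne i}G(\zeta_i,\zeta_j)-c(\bar\theta)+2\log r_i=\frac{\bar\theta}\pi\sum_{j\ne i}L_{ij}+O(1).
\end{equation}
Thus $b_i=O(\log\log n)$. Next, set $\Lambda_0=\Lambda$ in case (E), and
\begin{equation}\label{Lambda0}
\Lambda_0=\Big(2-\frac{\bar\theta}\pi\Big)\log n-\frac1S\sum_ia_ib_i\qquad\hbox{in case (M)}.
\end{equation}
The densities of the layers are chosen according to
\begin{equation}\label{thetai}
\Lambda_0+\Big(\frac{\theta_i}\pi-2\Big)\log n+b_i=0,\qquad i=1,\dots,k .
\end{equation}
Then $\theta_i=\bar\theta+O(\log\log n/\log n)$. In case (M) we have $\sum_i\theta_ia_i=M$ exactly.

With $Y=n(y-\zeta_i)$, we define
\[
\rho_i=\kappa_i\frac{a_i}{B(y)}\chi(y)\,n^2e^{U_{\theta_i}(Y,z)},
\]
where $\kappa_i$ is fixed by $\int_D\rho_i=\theta_ia_i$. Since $e^{U_{\theta_i}}\le C\jY^{-7/2}$, we have $\kappa_i=1+O(n^{-3/2})$. Our approximation is
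\[
\rho=\sum_i\rho_i,\qquad V=\GG\rho,\qquad W=e^{V+\Lambda_0}.
\]
For fixed $n$, all these objects depend continuously on $\zz$. We measure errors in the norm
\[
\|f\|_*=\sup_D\frac{|f|}w,\qquad w=\sum_iw_i .
\]
Note that $\int_Dw\le C$.

\begin{lemma}\label{lem:approx}
On $\{R_i\le\sqrt n\}$ we have
\begin{equation}\label{match}
V+\Lambda_0=U_{\theta_i}(Y,z)+2\log\frac n{r_i}+o(1).
\end{equation}
Moreover $\|W\|_*\le C$ and $\|W-\rho\|_*=o(1)$.
\end{lemma}

\begin{proof}
We have $\tau(\rho_i)=\theta_i$ and $\hat\rho_i=\kappa_i\chi^2e^{U_{\theta_i}}$, so that $\|\hat\rho_i-e^{U_{\theta_i}}\|_3\le Cn^{-1/2}$. By \eqref{pot} and Proposition \ref{prop:bubble}(i), it follows that $\NN\hat\rho_i=U_{\theta_i}-c(\theta_i)+o(1)$ on $\{R_i\le\sqrt n\}$. On this set we apply \eqref{Gin} to $\rho_i$ and \eqref{Gout} to $\rho_j$ for $j\ne i$. Since $n^{-1/2}\ll|\zeta_i-\zeta_j|$, we get
\[
V=U_{\theta_i}+\frac{\theta_i}\pi\log n+\theta_iH(\zeta_i,\zeta_i)+\sum_{j\ne i}\theta_jG(\zeta_i,\zeta_j)-c(\theta_i)+o(1).
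\]
The last three terms before the error add up to $b_i-2\log r_i+o(1)$, because $(\log\log n)^2/\log n\to0$ and $c$ is continuous. Now \eqref{thetai} gives \eqref{match}. In particular $W=(1+o(1))\rho_i$ on $\{R_i\le\sqrt n\}$.

Where $R_j\ge\sqrt n$, we have $\rho_j\le Cn^2R_j^{-7/2}\le Cn^{-1/4}w_j$. It remains to bound $W$ at a point where all the $R_j$ exceed $\sqrt n$. Let $R_i$ be the smallest of them. The others are at least $cn(\log n)^{-2k^2}$. By \eqref{Gall} and \eqref{thetai},
\[
W\le(\log n)^Cn^2R_i^{-\theta_i/\pi}\le C(\log n)^Cn^{-1/4}w_i .
\]
Since $\|\rho\|_*\le C$, the lemma follows.
\end{proof}

\section{The reduction scheme}\label{sec:reduction}

With $Y=n(y-\zeta_i)$, let
\[
K_i=\frac{n^2}{B(y)}\eta(Y)Y_1 .
\]
Then $|K_i|\le Cw_i$ and $\int_DK_i=0$. We first solve the projected problem
\begin{equation}\label{proj}
v=\GG\Big(e^{v+\Lambda}+\sum_ic_iK_i\Big),\qquad\int_DK_iv=0\quad(i=1,\dots,k),
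\end{equation}
together with the side condition $\int_De^{v+\Lambda}=M$ in case (M), or $\Lambda=\Lambda_0$ in case (E). All functions are $n$-symmetric.

The associated linear problem is the following. Given $g$ and $\beta\in\R^k$, find $\psi\in C(\overline D)$, $\ell\in\R$ and $c\in\R^k$ such that
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\psi=\ell+\GG\Big(W\psi+g+\sum_ic_iK_i\Big),\qquad\int_DK_i\psi=\beta_i,\\
&\int_D(W\psi+g)=0\ \hbox{ in case (M)},\qquad\ell=0\ \hbox{ in case (E)}.
\end{aligned}\right.
\end{equation}
For the planar bubble one loses a logarithm at this stage \cite{DW,AP}. Thanks to Proposition \ref{prop:bubble}(ii), there is no loss here.

\begin{prop}\label{prop:lin}
For large $n$, problem \eqref{lin} has a unique solution, and
\[
\|\psi\|_\infty+|\ell|+|c|\le C\big(\|g\|_*+|\beta|\big).
\]
\end{prop}

\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. Suppose that, along a sequence $n\to\infty$, there are solutions with
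\[
\|\psi\|_\infty+|\ell|+|c|=1,\qquad\|g\|_*+|\beta|\to0 .
\]
We may assume that $\bar\theta\to\theta_*\in(\theta_0,4\pi)$, and that $c$ and the $a_i$ converge. Write $U=U_{\theta_*}$. Put
\[
f=W\psi+g+\sum_ic_iK_i,\qquad f_i=fw_i/w,\qquad\tau_i=\tau(f_i).
\]
Then $|f_i|\le Cw_i$ and $\psi=\ell+\sum_i\GG f_i$.

Fix $i$, and regard $\psi$ as a function of $(Y,z)$, extended evenly in $Y_2$. By \eqref{Gin} and \eqref{Gout}, on $\{R_i\le\sqrt n\}$ the function $\psi-\NN\hat f_i$ equals a constant up to $o(1)$. The functions $\NN\hat f_i$ are locally bounded in $C^1$. So a subsequence of $\psi$ converges locally uniformly on $\CC$ to a bounded function $\Psi$, even in $Y_2$ and in $z$.

On bounded sets of $\CC$ we have $w_i/w\to1$. By \eqref{match}, $\hat f_i$ converges pointwise to $e^U\Psi+c_i\eta Y_1/a_i$, where $c_i$ and $a_i$ now denote the limits. Hence $\Psi\in\XX$ and
\[
-\Delta\Psi=e^U\Psi+\frac{c_i}{a_i}\eta Y_1,\qquad\int_\CC\eta Y_1\Psi=0 .
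\]
Testing against $\pp_{Y_1}U\in\XX$ and using Proposition \ref{prop:bubble}(iii), we get $c_i=0$. By Proposition \ref{prop:bubble}(ii) and the evenness in $Y_2$, the function $\Psi$ is a multiple of $\pp_{Y_1}U$. The orthogonality condition then gives $\Psi=0$.

Thus $c\to0$, and $\hat f_i\to0$ pointwise for every $i$. By dominated convergence $\tau_i\to0$. By \eqref{pot} and Lemma \ref{lem:pot}(iii), $\NN^0\hat f_i\to0$ uniformly on $\CC$. So \eqref{Gall} gives
\begin{equation}\label{psiexp}
\psi=\ell+\sum_j\frac{\tau_j}\pi\log\frac n{1+R_j}+o(1)\qquad\hbox{uniformly on }\overline D .
\end{equation}
We evaluate this at $y=\zeta_i$, where $\psi\to0$:
\[
\ell+\frac{\tau_i}\pi\log n=o(1)+O(\log\log n)\max_j|\tau_j| .
\]
It follows that the numbers $\tau_i\log n$ are bounded, and then that $\tau_i\log n=-\pi\ell+o(1)$ for every $i$.

In case (E) we have $\ell=0$. In case (M) we have $\sum_ia_i\tau_i=\int_Df=0$, so $\ell\to0$. In both cases $\tau_i\log n\to0$, and \eqref{psiexp} yields $\|\psi\|_\infty\to0$. This contradicts the normalization.
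\end{proof}

\begin{prop}\label{prop:nonlin}
For large $n$ and every $\zz\in\OO_n$, problem \eqref{proj} with its side condition has a solution $(v_\zz,\Lambda_\zz,c_\zz)$ such that
\[
\|v_\zz-V\|_\infty+|\Lambda_\zz-\Lambda_0|+|c_\zz|=o(1).
\]
This solution is continuous in $\zz\in\OO_n$, and of class $C^1$ in the interior of $\OO_n$.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_0+\ell$ and $v=V+\psi-\ell$, so that $e^{v+\Lambda}=We^\psi$. Recall that $\int_D\rho=M$ in case (M). The problem is then equivalent to \eqref{lin} with
\[
g=W-\rho+W(e^\psi-1-\psi),\qquad\beta_i=-\int_DK_iV .
\]
By \eqref{match}, and since $U_{\theta_i}$ is even in $Y_1$, we have $\beta_i=o(1)$. By Lemma \ref{lem:approx}, $\|W-\rho\|_*=o(1)$. The map $\psi\mapsto W(e^\psi-1-\psi)$ from $\{\|\psi\|_\infty\le\epsilon_1\}$ into the norm $\|\cdot\|_*$ has Lipschitz constant $O(\epsilon_1)$.

Fix $\epsilon_1$ small, independently of $n$. By Proposition \ref{prop:lin} and the contraction principle, there is a unique solution with $\|\psi\|_\infty\le\epsilon_1$, and its size is $o(1)$. Uniqueness and the compactness of $\GG$ give continuity in $\zz$.

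In \eqref{proj} and the side condition, $\zz$ enters only through the $K_i$, which depend smoothly on it. The linearization in $(v,\Lambda,c)$ at our solution is \eqref{lin} with $W$ replaced by $We^\psi$. It is invertible by Proposition \ref{prop:lin}, since $\|We^\psi-W\|_*=o(1)$. The implicit function theorem gives the $C^1$ dependence.
\end{proof}

\section{The energy estimate}\label{sec:energy}

Consider the functional
\[
J(v,\Lambda)=\frac12\langle v,v\rangle-\int_De^{v+\Lambda}+M\Lambda,
\]
where the last term is omitted in case (E). The reduced energy is $\FF(\zz)=J(v_\zz,\Lambda_\zz)$. Put
\[
\Theta(S)=2M-\frac{M^2}{2\pi S}\ \hbox{ in case (M)},\qquad\Theta(S)=\frac{\theta^2S}{2\pi}\ \hbox{ in case (E)}.
\]
In both cases $\Theta'(S)=\bar\theta^2/2\pi\in(6\pi,8\pi)$.

\begin{prop}\label{prop:energy}
For large $n$ the following hold.
\begin{itemize}
\item[(i)] If $\zz$ is an interior critical point of $\FF$, then $c_\zz=0$. Hence $v_\zz$ solves \eqref{p} with $\ep^2=e^{\Lambda_\zz}$.
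\item[(ii)] Uniformly on $\OO_n$,
\begin{equation}\label{Fexp}
\FF(\zz)=\Theta(S)\log n-\frac{\bar\theta^2}{2\pi}\sum_{i\ne j}a_iL_{ij}+O(1).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $\pp_j$ be the derivative with respect to $\zeta_j$ along $\II$. Either $\pp_\Lambda J=0$ at our solution, or $\Lambda$ is constant. So \eqref{proj} gives $\pp_j\FF=\sum_ic_i\int_DK_i\,\pp_jv_\zz$. Differentiating the constraints $\int_DK_iv_\zz=0$, we obtain
\[
\pp_j\FF=-c_j\int_D(\pp_jK_j)\,v_\zz=c_jn\int_{\CC\cap\{Y_2>0\}}\pp_{Y_1}(\eta Y_1)\,v_\zz .
\]
Constants do not contribute to the last integral. By \eqref{match} and Proposition \ref{prop:nonlin}, it equals $-\frac12\int_\CC\eta Y_1\pp_{Y_1}U_{\theta_j}+o(1)$. This is positive by Proposition \ref{prop:bubble}(iii), so $\pp_j\FF=0$ forces $c_j=0$.

(ii) Let $\phi=v_\zz-V$. Then $\|\phi\|_\infty\le C$, and $\phi=\GG f$ with $\|f\|_*\le C$. Therefore
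\[
\langle v_\zz,v_\zz\rangle=\int_D\rho V+2\int_D\rho\phi+\int_Df\phi=\int_D\rho V+O(1).
\]
The mass of $\rho_i$ in $\{R_i\ge\sqrt n\}$ is $O(n^{-3/4})$, and $|V|\le C\log n$ by \eqref{Gall}. Using \eqref{match} and $\int_\CC e^{U_{\theta_i}}|U_{\theta_i}|\le C$, we find
\[
\int_D\rho V=(2\log n-\Lambda_0)\sum_i\theta_ia_i+O(1).
\]
Also $\int_De^{v_\zz+\Lambda_\zz}=O(1)$.

In case (M) these estimates give $\FF=M\log n+\frac12M\Lambda_0+O(1)$. In case (E) we have $2\log n-\Lambda_0=\frac\theta\pi\log n$ and $\theta_i=\theta-\pi b_i/\log n$. Using \eqref{Lambda0} in the first case, we obtain in both
\[
\FF=\Theta(S)\log n-\frac{\bar\theta}2\sum_ia_ib_i+O(1).
\]
Now \eqref{bi} gives \eqref{Fexp}.
\end{proof}

\section{Proofs of Theorems \ref{theo1}, \ref{theo2} and \ref{theo3}}\label{sec:proofs}

We first locate a critical point of $\FF$, in both cases (M) and (E).

\begin{lemma}\label{lem:max}
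For large $n$, every maximum point $\zz^n$ of $\FF$ on $\OO_n$ is an interior point, and $a(\zeta_i^n)\to a_*$ for every $i$.
\end{lemma}

\begin{proof}
Place $k$ points, with spacing $1/\log n$, next to a maximum point of $a$. Then $S\ge ka_*-C/\log n$ and $L_{ij}\le\log\log n$. By \eqref{Fexp},
\begin{equation}\label{lower}
\max_{\OO_n}\FF\ge\Theta(ka_*)\log n-8\pi k^2a_*\log\log n-C .
\end{equation}
On the other hand $L_{ij}\ge-C$, so on all of $\OO_n$
\[
\FF\le\Theta(ka_*)\log n-6\pi(ka_*-S)\log n+C .
\]
Hence $ka_*-S\to0$ at $\zz^n$. By (A), no $\zeta_i^n$ is an endpoint of $\II$.

Finally, suppose that $|\zeta_i^n-\zeta_j^n|=(\log n)^{-2k^2}$ for some $i\ne j$. Since $a_i+a_j\ge a_*$, formula \eqref{Fexp} gives
\[
\FF(\zz^n)\le\Theta(ka_*)\log n-12\pi k^2a_*\log\log n+C,
\]
which contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
We work in case (M). By Lemma \ref{lem:max} and Proposition \ref{prop:energy}(i), the function $v_n=v_{\zz^n}$ solves \eqref{p} with $\ep_n^2=e^{\Lambda_{\zz^n}}$. It is smooth and positive, and $u_n=\ep_n^2e^{v_n}$ has mass $M$. Since $S\to ka_*$, both $\bar\theta$ and the $\theta_i$ tend to $\theta$.

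By Lemma \ref{lem:approx} and Proposition \ref{prop:nonlin}, $\|u_n-\rho\|_*\to0$. Each $\rho_i$ is $n$-symmetric, has mass $\theta_ia_i$, and concentrates at $\Xi(\zeta_i^n)$. This gives (i). Statement (ii) follows from \eqref{match} and the definition of $y$.

The value of $\ep_n$ follows from \eqref{Lambda0}. Since $\log u_n-v_n=\Lambda_{\zz^n}$, we have $\mathcal E(u_n,v_n)=\FF(\zz^n)+M$. Then \eqref{Fexp} completes the proof of (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
We work in case (E), where $n\to\infty$ as $\ep\to0$. The argument just given provides a solution satisfying (i) and (ii). Its mass is $\sum_i\theta_ia_i+o(1)=k\theta a_*+o(1)$.

By (ii) and Proposition \ref{prop:bubble}(iii), on $\Xi(\zeta_1^n)$ this solution has a non-zero Fourier coefficient in $\omega$ at the frequency $n$. If it is also $n'$-symmetric, then $n'$ divides $n$. Exchanging the roles, we see that $n$ and $n'$ give the same solution only if $n=n'$. The admissible $n$ are the integers between $\ep^{-2\pi/(\theta''-2\pi)}$ and $\ep^{-2\pi/(\theta'-2\pi)}$, which gives the count.
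\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Take a global maximum point of $a$ on $\gamma$. If its component in $\gamma$ is an open arc, then $a\to0$ at both ends. If it is a closed curve, then $a$ is not constant on it, because the level sets of $a$ contain no closed curve. In both cases there is an arc satisfying (A) with $a_*=\max_\gamma a$.

Let $k_0$ be an integer larger than $\theta_0/(4\pi-\theta_0)$. For $k\ge k_0$ we have $(k+1)\theta_0<4\pi k$. So the intervals $(k\theta_0,4\pi k)$, $k\ge k_0$, cover $(k_0\theta_0,\infty)$. Every $M>k_0\theta_0a_*$ is therefore of the form $k\theta a_*$ with $\theta\in(\theta_0,4\pi)$, and Theorem \ref{theo2} applies. We take $C_0=k_0\theta_0$.
\end{proof}

\section{The logarithmic sensitivity}\label{sec:log}

In this section $d=N-1\ge3$, $p_*=\frac{d+2}{d-2}=\frac{N+1}{N-3}$ and $\CC=\R^d\times(\R/2\pi\mathbb Z)$. Functions on $\CC$ are even in $z$ and in $Y_d$, and radial in $(Y_1,\dots,Y_{d-1})$. In this class we set
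\[
\YY=\{f:\|f\|_{d+1}<\infty\},\qquad\XX=\{\phi:\|\phi\|_{d-2}+\|\Delta\phi\|_{d+1}<\infty\}.
\]
By Lemma \ref{lem:pot}, the operator $\Delta:\XX\to\YY$ is a symmetric isomorphism. Multiplication by a function $q$ with $\|q\|_{7/2}<\infty$ is compact from $\XX$ to $\YY$. We only consider exponents $p$ with $(p-1)(d-2)>7/2$, which includes a neighbourhood of $p_*$.

\begin{prop}\label{prop:power}
For every $p<p_*$ close enough to $p_*$, there is a positive solution $U\in\XX$ of $-\Delta U=U^p$ such that $\Delta+pU^{p-1}$ is injective on $\XX$, and $|D^jU|\le C\jY^{2-d-j}$ for $j=0,1,2$.
\end{prop}

\begin{proof}
We follow the three steps of Proposition \ref{prop:bubble}, with $p$ in the role of $m$. Let
\[
U^\delta=\Big(\frac{\sqrt{d(d-2)}\,\delta}{\delta^2+|Y|^2}\Big)^{\frac{d-2}2}.
\]
The operator $-\Delta_Y-p_*(U^\delta)^{p_*-1}$ has exactly one negative eigenvalue. Its decaying kernel is spanned by $\pp_\delta U^\delta$ and the $\pp_{Y_i}U^\delta$, see \cite{BE}. Write the negative eigenvalue as $-\delta_0^2/\delta^2$. Let $Z$ be the eigenfunction for $\delta=\delta_0$, and let $Z_0=\pp_\delta U^\delta|_{\delta_0}$. Our symmetries exclude the translations, so the kernel of $\Delta+p_*(U^{\delta_0})^{p_*-1}$ in $\XX$ is spanned by $Z_0$ and $Z\cos z$. By scaling,
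\begin{equation}\label{logint}
\int(U^{\delta_0})^{p_*}\log U^{\delta_0}\,Z_0=-\frac{d-2}{2\delta_0(p_*+1)}\int(U^{\delta_0})^{p_*+1}\ne0 .
\end{equation}

Consider $F(\delta;\phi,p)=\Delta(U^\delta+\phi)+(U^\delta+\phi)^p$, for $\phi\in\XX$ with $\int(U^{\delta_0})^{p_*-1}Z_0\phi=0$. Near $(\delta_0;0,p_*)$ the function $U^\delta+\phi$ is comparable to $\jY^{2-d}$, so $F$ is smooth with values in $\YY$. It vanishes at $(\delta;0,p_*)$. Its derivative there is
\[
(\psi,\dot p)\mapsto\Delta\psi+p_*(U^\delta)^{p_*-1}\psi+\dot p\,(U^\delta)^{p_*}\log U^\delta,
\]
which is Fredholm of index zero. At $\delta_0$, testing against $Z_0$ and using \eqref{logint} shows that the kernel is spanned by $(Z\cos z,0)$. The range is the orthogonal complement of $Z\cos z$. Transversality holds because the eigenvalue $-\delta_0^2/\delta^2$ has non-zero derivative. We obtain a smooth curve of exponents $p_t$ and solutions $U=U^{\delta_t}+tZ\cos z+O(t^2)$. The bounds on $D^jU$ follow from Lemma \ref{lem:pot}(ii).

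Testing the equation against $U$ and against $Y\cdot\nabla_YU$ gives
\[
\Big(\frac d{p_t+1}-\frac{d-2}2\Big)\int_\CC U^{p_t+1}=\int_\CC U_z^2 .
\]
Hence $p_t=p_*-ct^2+O(t^3)$ with $c>0$, and $\dot p_t<0$ for small $t>0$.

Let $L=\Delta+p_tU^{p_t-1}$ and $U^\sharp=Y\cdot\nabla_YU+\frac2{p_t-1}U$. Then
\[
L\pp_tU=-\dot p_tU^{p_t}\log U,\qquad LU^\sharp=-2U_{zz}.
\]
Both $\pp_tU$ and $U^\sharp$ lie in $\XX$, since $U_{zz}=\pp_z\NN(p_tU^{p_t-1}U_z)\in\YY$. So any $\psi\in\XX$ with $L\psi=0$ satisfies
\[
\int\psi\,U^{p_t}\log U=0,\qquad\int\psi_zU_z=0 .
\]
Suppose that such functions $\psi_j$, of norm one in $\XX$, exist along a sequence $t_j\downarrow0$. By compactness a subsequence converges in $\XX$ to $\alpha Z_0+\beta Z\cos z\ne0$. The first identity and \eqref{logint} give $\alpha=0$. The second, divided by $t_j$, gives $\beta=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo4}]
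Choose $p_N>\frac{N+2}{N-2}$ so that Proposition \ref{prop:power} holds for $p\in(p_N,p_*)$, and let $U$ be the corresponding solution.

The boundary $\pp D$ contains a circle $\Xi$ in the plane $\{x''=0\}$. Since $\mu$ is arbitrary, we may assume after a dilation that its radius is $1$. Near $\Xi$ we use Fermi coordinates $(y,\omega)$. Here $(y_1,\dots,y_{d-1})$ are normal coordinates on $\pp D$ in the directions $x''$, and $y_d=\dist(x,\pp D)$. Then $\pp_\nu=\pp_{y_d}$ and
\[
\Delta=\Delta_{y,\omega}+O(|y|)D^2+O(1)D .
\]
We look for $v=n^{2/(p-1)}w$, where $w$ is $n$-symmetric and
\begin{equation}\label{weq}
w=\GG_\mu(n^2|w|^p).
\end{equation}
Here $\GG_\mu$ is the inverse of $-\Delta+\mu$ with Neumann conditions.

Put $|f|_q=\sup_D(1+n\dist(x,\Xi))^q|f|$, and fix $\alpha=\frac34(d-2)$. The kernel of $\GG_\mu$ is bounded by $C|x-\tilde x|^{2-N}$. Near $\Xi$, its integral in the angle is bounded by $C|y-\tilde y|^{2-d}$. Since $0<\alpha<d-2$, it follows that
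\begin{equation}\label{Gmu}
|\GG_\mu(n^2f)|_\alpha\le C|f|_{\alpha+2},
\end{equation}
with $C$ independent of $n$.

Let $w_0=\chi(|y|)U(ny,n\omega)$, where $\chi$ is a cut-off function equal to $1$ near $0$. It satisfies the Neumann condition. For $w=w_0+\phi$, equation \eqref{weq} becomes
\[
\phi-\GG_\mu(n^2pw_0^{p-1}\phi)=\GG_\mu\big(n^2(E+Q(\phi))\big),
\]
where
\[
E=n^{-2}(\Delta w_0-\mu w_0)+w_0^p,\qquad Q(\phi)=|w_0+\phi|^p-w_0^p-pw_0^{p-1}\phi .
\]
The bounds on $D^jU$ give $|E|\le Cn^{-1}(1+n|y|)^{1-d}$. Hence $|E|_{\alpha+2}\le C(n^{-1}+n^{\alpha+2-d})\to0$. We have $|w_0|_\alpha\le C$ and $\alpha(p-1)>2$. So the Lipschitz constant of $Q$, from $\{|\phi|_\alpha\le\epsilon_1\}$ into the norm $|\cdot|_{\alpha+2}$, tends to zero with $\epsilon_1$, uniformly in $n$.

We claim that, for large $n$, the operator on the left has an inverse that is bounded in $|\cdot|_\alpha$ uniformly in $n$. Otherwise, by the Fredholm alternative, there is a sequence with
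\[
|\phi_n|_\alpha=1,\qquad|\phi_n-\GG_\mu(n^2pw_0^{p-1}\phi_n)|_\alpha\to0 .
\]
By elliptic estimates for $\GG_\mu(n^2pw_0^{p-1}\phi_n)$, a subsequence of $\phi_n$ converges locally uniformly in the variables $(ny,n\omega)$. After even reflection, the limit $\Psi$ solves $\Delta\Psi+pU^{p-1}\Psi=0$ on $\CC$, with $\|\Psi\|_\alpha\le C$.

By Lemma \ref{lem:pot}, $\Psi=\NN(pU^{p-1}\Psi)$. Iterating this identity improves the decay until $\Psi\in\XX$. Thus $\Psi=0$. Since $|w_0^{p-1}|_{7/2}\le C$, we conclude that $|w_0^{p-1}\phi_n|_{\alpha+2}\to0$. Then \eqref{Gmu} gives $|\phi_n|_\alpha\to0$, a contradiction.

The contraction principle now provides a solution of \eqref{weq} with $|w-w_0|_\alpha\to0$. It is positive by the maximum principle. So $v=n^{2/(p-1)}w$ solves \eqref{lnt}, and $\max v\ge cn^{2/(p-1)}\to\infty$.
\end{proof}

\section{Appendix}

Let $d\ge2$ and $\CC=\R^d\times(\R/2\pi\mathbb Z)$. With respect to the measure $dY\,dz/2\pi$, the fundamental solution of $-\Delta$ on $\CC$ is $E_0(Y)+E_1(Y,z)$. Here $E_0$ is the fundamental solution in $\R^d$, equal to $-\frac1{2\pi}\log|Y|$ if $d=2$, and
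\[
E_1=2\sum_{j\ge1}E^{(j)}(Y)\cos jz,
\]
where $E^{(j)}$ is the decaying fundamental solution of $-\Delta_Y+j^2$. We set $\NN f=(E_0+E_1)*f$.

\begin{lemma}\label{lem:pot}
Let $\|f\|_q<\infty$, where $q=3$ if $d=2$ and $q>2$ if $d\ge3$. Then $\|\pp_z\NN f\|_q\le C\|f\|_q$, and the following hold.
\begin{itemize}
\item[(i)] If $d=2$, estimate \eqref{pot} holds.
\item[(ii)] Let $d\ge3$. If $q<d$, then $\|\NN f\|_{q-2}\le C\|f\|_q$. If $q>d$, then
\[
\|\NN f\|_{d-2}+\|\nabla\NN f\|_{d-1}\le C\|f\|_q .
\]
If $\|f\|_{d+1}+\|\nabla f\|_{d+1}<\infty$, then $\|D^2\NN f\|_d<\infty$.
\item[(iii)] If $f_j\to f$ almost everywhere and $\|f_j\|_q$ is bounded, then $\NN f_j\to\NN f$ locally uniformly.
\item[(iv)] If $\Psi$ is bounded and $-\Delta\Psi=f$, then $\Psi-\NN f$ is constant. If moreover $d=2$, then $m(f)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Near the origin, $E_0+E_1$ is a multiple of $|(Y,z)|^{1-d}$ plus a smooth function. Hence $E_1$ and $\nabla E_1$ are locally integrable. They also decay exponentially as $|Y|\to\infty$. Therefore
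\[
\|E_1*f\|_q+\|\nabla E_1*f\|_q\le C\|f\|_q .
\]
The remaining part $E_0*f$ is the Euclidean potential of the $z$-average of $f$, and does not depend on $z$. This proves the first assertion.

Let $d=2$, $\|f\|_3\le1$ and $|Y|\ge2$. We split the convolution into the regions $|Y'|\le|Y|/2$ and $|Y'|>|Y|/2$, and obtain
\[
\Big|E_0*f+\frac{m(f)}{2\pi}\log|Y|\Big|+|Y|\,\Big|\nabla E_0*f+\frac{m(f)}{2\pi}\frac Y{|Y|^2}\Big|\le C\frac{\log|Y|}{|Y|}.
\]
This proves (i). The same splitting gives the first two estimates in (ii). For the last one, write $D^2(E_1*f)=\nabla E_1*\nabla f$, and apply interior estimates to $E_0*f$ on the ball of centre $Y$ and radius $|Y|/2$.

Statement (iii) follows from dominated convergence and the local $C^1$ bounds. For (iv), the function $\Psi-\NN f$ lifts to a harmonic function on $\R^{d+1}$ with at most logarithmic growth, so it is constant. If $d=2$, the boundedness of $\NN f$ and (i) force $m(f)=0$.
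\end{proof}

\end{document}
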